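\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,tikz-cd,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sTw}{\mathsf{Tw}}
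\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Br}{\mathfrak{Br}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HHH}{\mathrm{HHH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Cab}{\mathrm{Cab}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

\title{Cables, Hilbert schemes and knot homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a cabling formula for the triply graded Khovanov--Rozansky homology. To any knot $K$ we attach a complex of coherent sheaves on the Hilbert scheme of $n$ points on the plane. The homology of the satellite of $K$ with a pattern $\gamma\in\Br_n$ is the hypercohomology of the tensor product of this complex and the complex of $\gamma$. On an open chart we identify the complex of $K$ with its $\Lambda^n$-colored homology. We derive a homological Rosso--Jones formula, a formula for all two-strand cables of any knot, and the exact growth rate of the homology of the $(n,p)$-cables.
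\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Oblomkov and Rozansky realized the homology of a closed braid as the hypercohomology of a complex of sheaves on a Hilbert scheme \cite{OR1}. In \cite{OR2} they showed that the Jucys--Murphy braids, and hence the full twist, act on their complexes by line bundles, and they named a cabling formula as a next goal. For the HOMFLY-PT polynomial such a formula goes back to Rosso and Jones \cite{RJ}. It separates the companion from the pattern and diagonalizes the twisting. In this paper we prove a cabling formula for the original triply graded homology \cite{KR,Kh}. It holds for every knot and every braid pattern.

We first fix the notation and recall what is known when the companion is trivial. We work over $\CC$ and assume $n\ge2$. The homology $\HHH(L)$ of a link is graded by monomials in $a,q,t$ with half-integer exponents, and $\ch$ denotes the graded dimension. A monomial in front of an object shifts its grading. We put
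\[
\tau=(qt)^{1/2},\qquad u=a/\tau .
\]
For a knot, $\ch\HHH(K)=\frac{1+a}{1-q}P(K)$, where $P(K)$ is the Poincar\'e polynomial of the reduced homology $\overline{\HHH}(K)$. A braid $\gamma\in\Br_n$ has closure $L(\gamma)$ and exponent sum $e(\gamma)$, and we set $g(\gamma)=(e(\gamma)-n+1)/2$. The Coxeter braid is $c=\sigma_1\cdots\sigma_{n-1}$ and the full twist is $Tw=c^n$.

The torus $(\CC^*)^2$ acts on $\Hilb_n=\Hilb_n(\CC^2)$, and the coordinates $x,y$ have weights $q,t$. Let $T$ be the cover of this torus on which $q^{1/2},t^{1/2}$ are defined. A \emph{periodic complex} is a $T$-equivariant quasi-coherent sheaf with a differential of weight $\tau$. We denote by $\cD$ the derived category of periodic complexes on $\Hilb_n$ with coherent cohomology, and by $\bH$ the hypercohomology. Tensor products and restrictions are derived. Let $\mathcal B$ be the tautological bundle and $\cO(1)=\det\mathcal B$. Ho and Li proved a version of a conjecture from \cite{GNR} which reads as follows in our conventions.

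\begin{theorem}[\cite{HL}]\label{thm:HL}
For every $\gamma\in\Br_n$ there is $\bS_\gamma\in\cD$ such that
\[
\HHH(L(\gamma))\cong u^{g(\gamma)}\bigoplus_j a^j\,\bH(\Lambda^j\mathcal B^\vee\otimes\bS_\gamma).
\]
\end{theorem}

We recall the construction of $\bS_\gamma$ in section~\ref{sec:functionals}.

\subsection{The cabling formula}
Let $K(\gamma)$ be the satellite of a zero-framed knot $K$ with the pattern $\gamma\in\Br_n$. In particular $K_{n,p}=K(c^p)$ is the $(n,p)$-cable. Let $Z\subset\Hilb_n$ be the punctual Hilbert scheme. Our main result is the following

\begin{theorem}\label{thm:main}
For every knot $K$ and every $n$ there is an $a$-graded complex $\bF_K\in\cD$ such that for all $\gamma\in\Br_n$ and $k\in\ZZ$
\begin{equation}\label{eq:main}
\HHH\big(K(\gamma\cdot Tw^k)\big)\cong u^{g(\gamma)+k\binom n2}\,\bH\big(\bF_K\otimes\bS_\gamma\otimes\cO(k)\big).
\end{equation}
Moreover, for all $k\in\ZZ$
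\begin{equation}\label{eq:punctual}
(1+a)\,P(K_{n,kn+1})=u^{k\binom n2}\ch\bH\big(Z,\bF_K|_Z\otimes\cO(k)\big).
\end{equation}
\end{theorem}

We construct $\bF_K$ from a braid presentation of $K$. We do not need, and do not prove, that it is independent of the presentation. Patterns that are not closed braids are not treated here.

The closest earlier result is due to Gorsky and Wedrich \cite{GW}. They obtained a spectral sequence for the homology of a satellite whose first page is built from Schur functors of the companion. Gorsky, Hogancamp and Wedrich \cite{GHW} introduced the derived trace of the Soergel category and proposed to apply it to cabling. For a torus knot $K=T(r,s)$, the homology of $K_{n,rsn+1}$ is computed in \cite{CGHM}.

\subsection{Colored homology and the Rosso--Jones formula}
Let $U\subset\Hilb_n$ be the open set of ideals $(f(x),y-h(x))$ with $f$ monic of degree $n$. Forgetting $h$ defines $\pi\colon U\to\mathrm{Sym}^n\CC=\mathrm{Spec}\,S$, where $S$ is the ring of symmetric polynomials. The $\Lambda^n$-colored homology of $K$ is computed by a complex $C_n(K)$ of $S$-modules. It is the antisymmetric part of the complex of the $n$-cable, see section~\ref{sec:colored}.

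\begin{theorem}\label{thm:chart}
We have $\bF_K|_U\cong\pi^*C_n(K)$.
\end{theorem}

We define the reduced colored Poincar\'e series and the reduced colored rank by
\[
P_{\Lambda^n}(K)=\frac{\ch H^*(C_n(K)\otimes_S\CC)}{\prod_{j=0}^{n-1}(1+aq^{-j})},\qquad
d_n(K)=2^{-n}\dim H^*(C_n(K)\otimes_S\CC).
\]
Both equal $1$ for the unknot; compare \cite{We}. The fixed points of $T$ are the monomial ideals $I_\lambda$, $\lambda\vdash n$, with $I_{(n)}=(x^n,y)$. The weight $T_\lambda$ of $\cO(1)$ at $I_\lambda$ is the product of $q^it^j$ over the monomials $x^iy^j\notin I_\lambda$.

\begin{theorem}\label{thm:RJ}
Suppose that the closure of $\gamma\in\Br_n$ is a knot. There are rational functions $R_\lambda$, depending on $K$ and $\gamma$, such that for all sufficiently large $k$
\[
P\big(K(\gamma\cdot Tw^k)\big)=u^{k\binom n2}\sum_{\lambda\vdash n}T_\lambda^k\,R_\lambda .
\]
Here
\[
R_{(n)}=(uq)^{g(\gamma)}\,P_{\Lambda^n}(K)\prod_{j=1}^{n-1}\frac{1+aq^{-j}}{1-tq^{-j}},
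\]
and $R_{(1^n)}$ is obtained from $R_{(n)}$ by exchanging $q$ and $t$.
\end{theorem}

The other coefficients are local invariants of $\bF_K\otimes\bS_\gamma$ at the points $I_\lambda$. We do not claim that they factor in the same way. The coefficient $R_{(n)}$ already determines the size of the homology.

\begin{cor}\label{cor:growth}
For every knot $K$, as $p\to+\infty$ through integers coprime to $n$,
\[
\dim\overline{\HHH}(K_{n,p})=d_n(K)\,\frac{(2p)^{n-1}}{n!}+O(p^{n-2}).
\]
\end{cor}

For $n=2$ there are no other coefficients, and we can also remove the restriction on $k$. Put $h(d)=(q^{d+1}-t^{d+1})/(q-t)$ for $d\ge-1$, and let $h(d)$ be $-\tau$ times the same expression for $d<-1$.

\begin{theorem}\label{thm:two}
For every knot $K$ there are monomials $\mu_i$ and integers $l_i$ such that
\[
\sum_i\mu_iq^{l_i}=(1+a)(1+a/q)P_{\Lambda^2}(K),\qquad
(1+a)P(K_{2,2k+1})=u^k\sum_i\mu_i\,h(k+l_i)
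\]
for all $k\in\ZZ$. For large $k$,
\[
P(K_{2,2k+1})=u^k\,\frac{q^k(q+a)\,P_{\Lambda^2}(K)(q,t)-t^k(t+a)\,P_{\Lambda^2}(K)(t,q)}{q-t}.
\]
\end{theorem}

As a check, the colored superpolynomial of the trefoil starts with $u^2(q^2+t+t/q+t^2/q^2)$. With this input the last formula gives rank $4k-1$ in the lowest $a$-degree. For $k\ge6$ this is the Euler number of the compactified Jacobian of the corresponding singularity \cite{Pi}.

Expansions of this shape were proposed for superpolynomials of torus knots and iterated torus knots in \cite{DMMSS,CD}. It is also known that infinite twisting produces colored homology \cite{Ca,Ho2}. That limit controls the homology near one end of the range of degrees. The theorems above describe the entire homology at finite twisting.

\subsection{The cabling functor}
The method is to work with the trace $\cT_n$ of the category of complexes of Soergel bimodules. Let $K$ be the closure of $\beta\in\Br_m$. We lift cabling along $\beta$ to a functor $\Cab$ and obtain a diagram which commutes up to grading shifts:
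\[
\begin{tikzcd}[column sep=3cm]
\Br_n\arrow[r,"\gamma\mapsto\beta^{(n)}\gamma"]\arrow[d]&\Br_{mn}\arrow[d]\\
\cT_n\arrow[r,"\Cab"]\arrow[d,"\cS"']&\cT_{mn}\arrow[d,"\HHH"]\\
\cD\arrow[r,"\bH(\bF_K\otimes-)"]&\mathrm{Vect}.
\end{tikzcd}
\]
To control the twisting we need the following statement.

\begin{prop}\label{prop:twist}
The functor $\cS$ intertwines insertion of the full twist and tensoring with $\cO(1)$.
\end{prop}

This is the Soergel counterpart of the theorem of \cite{OR2}, and it was predicted in \cite{GNR}. The theorem of \cite{OR2} concerns matrix factorizations and does not apply to $\cT_n$, so we give a proof. That proof and the proof of Theorem~\ref{thm:chart} use the same fact: all our functors are linear over the differential forms on $\mathrm{Sym}^n\CC$. On the Hilbert scheme these forms become the vector fields $x^r\partial_y$, which appear in \cite{GHM} as tautological operators.

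In section~\ref{sec:traces} we recall the trace and relate it to the Hilbert scheme. Section~\ref{sec:twist} proves Proposition~\ref{prop:twist}. In section~\ref{sec:cables} we construct $\bF_K$, compute the complexes of the patterns, and prove the theorems.

\section{Traces and sheaves}\label{sec:traces}

Our categories are idempotent complete pretriangulated dg categories, and functors commute with grading shifts. An element of weight $q^{i/2}t^{j/2}$ has cohomological degree $j$, so differentials have weight $\tau$. We write $\Hom^*$ for the cohomology of the morphism complex, summed over all weights.

\subsection{Soergel bimodules}
Let $R=\CC[x_1,\dots,x_n]$ with $x_i$ of weight $q$. Let $W=S_n$, $p_r=\sum x_i^r$ and $S=R^W$. Soergel bimodules are generated by $B_i=R\otimes_{R^{s_i}}R$. Their bounded complexes form an $S$-linear monoidal category $\cC_n$. The Rouquier complex $F_b$ of a braid $b$ is determined by
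\[
F_{\sigma_i}=q^{-1/2}[B_i\to R],
\]
with $B_i$ in degree zero. If $w$ is the permutation of $b$, then $F_b$ is quasi-isomorphic, as a complex of bimodules, to the twisted bimodule $q^{e(b)/2}R_w$.

Let $\HH^j$ be Hochschild cohomology, applied termwise and shifted so that $\HH^j(R)$ is generated in weight $1$. By \cite{Kh},
\begin{equation}\label{eq:HHH}
\HHH(L(b))=u^{g(b)}\,t^{-(n-1)/2}\bigoplus_ja^jH^*\big(\HH^j(F_b)\big).
\end{equation}
Variables on the same component of the link act on this space in the same way. For a knot it is a free $\CC[x]$-module of finite rank \cite{Ra}. The polynomial $P(K)$ is symmetric in $q$ and $t$ \cite{GHM}.

\subsection{The trace}
The trace of a monoidal category $\cA$ with coefficients in a bimodule category $\mathcal M$ is $\Tr(\cA,\mathcal M)=\cA\otimes_{\cA\otimes\cA^{\mathrm{rev}}}\mathcal M$. This is a symmetric monoidal functor of the pair. Hence the traces of $S$-linear pairs, and of $S$-linear functors between them, are linear over the algebra of Hochschild chains of $S$. That algebra is
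\[
\Omega_S=S[dp_1,\dots,dp_n],
\]
with zero differential and $dp_r$ in degree $-1$. Similarly $\Omega_R=R[\theta_1,\dots,\theta_n]$, where $\theta_i=dx_i$ has weight $q/\tau$. By \cite{So}, $\Omega_S=\Omega_R^W$.

Let $\cT_n=\Tr(\cC_n,\cC_n)$, with the universal functor $\tr\colon\cC_n\to\cT_n$. Put $\bE=\End(\tr R)$. The inclusion $\mathrm{Perf}(R)\subset\cC_n$ induces a map $f\colon\Omega_R\to\bE$.

\begin{theorem}[\cite{GHW,HL}]\label{thm:trace}
\begin{enumerate}
\item The object $\tr R$ generates $\cT_n$. The dg algebra $\bE$ is formal, with cohomology $\sE=\Omega_R\rtimes W$, and $f$ induces the inclusion $\Omega_R\subset\sE$.
\item For Soergel bimodules $X,X'$ the complex $\Hom(\tr X,\tr X')$ lies in degrees $\le0$. Its $H^0$ is the morphism space of the ordinary horizontal trace. It is spanned by the maps $Y\otimes X\to X'\otimes Y$, where $Y$ is a tensor product of bimodules $B_i$.
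\item The functors $\HH^j$ factor through $\tr$.
\end{enumerate}
\end{theorem}

By (2), the traces of Soergel bimodules generate the heart of a weight structure on $\cT_n$. By (1), $\tr R$ alone generates this heart. So the trace of a Soergel bimodule is a summand of a sum of $q$-shifts of $\tr R$.

\subsection{Conjugation by braids}
The first lemma is a form of the naturality of cabled crossings. The idea of comparing with the derived category of bimodules is taken from \cite{LMRSW}.

\begin{lemma}\label{lem:conj}
Suppose that conjugation by $b\in\Br_n$ permutes the generators $\sigma_i$, $i\in I$. Let $\cA\subset\cC_n$ be the monoidal subcategory generated by $B_i$, $i\in I$. On $\cA$, conjugation by $F_b$ is isomorphic, as an $S$-linear monoidal functor, to relabeling the variables by the permutation $w$ of $b$.
\end{lemma}

\begin{proof}
Up to shifts, $B_i$ is the cone of a map $R\to F_{\sigma_i}$ which spans the space of maps of its weight. Thus $b\sigma_ib^{-1}=\sigma_j$ implies $F_bB_iF_b^{-1}\simeq B_j$. So both functors send the Soergel bimodules of $\cA$ to Soergel bimodules.

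Morphism complexes between Soergel bimodules lie in degree zero, and they agree with the degree zero morphisms in the derived category of bimodules. It therefore suffices to give an ordinary natural monoidal isomorphism in that derived category. There $F_b$ is a shift of $R_w$, which gives the isomorphism. It extends from the Soergel bimodules of $\cA$ to their bounded complexes.
\end{proof}

Let $\cA_w$ be the regular $\cA$-bimodule with one action twisted by $w$. By the lemma, $X\mapsto F_b\otimes X$ is a map of bimodules $\cA_w\to\cC_n$. It induces an $\Omega_S$-linear functor
\begin{equation}\label{eq:insert}
\Tr(\cA,\cA_w)\longrightarrow\cT_n,\qquad X\mapsto\tr(F_b\otimes X).
\end{equation}
For $b=Tw$ and $\cA=\cC_n$ this is the insertion of the full twist. It is an autoequivalence of $\cT_n$.

\begin{lemma}\label{lem:strict}
The quasi-isomorphism $\bE\simeq\sE$ can be chosen so that $f$ becomes the inclusion. Then the class in the Hochschild cohomology $HH^*(\sE)$ by which $z\in\Omega_S$ acts on $\cT_n$ is the class of the central element $z\in\sE$.
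\end{lemma}

\begin{proof}
The restriction $HH^s(\sE)\to HH^s(\Omega_R,\sE)$ is an isomorphism onto the $W$-invariants. Start with any quasi-isomorphism inducing the identity on cohomology. Then $f$ is an $A_\infty$-morphism whose linear term is the inclusion. Its first nonzero higher term $f_s$ is a Hochschild cocycle.

Apply Lemma~\ref{lem:conj} with $I=\emptyset$ and $b=\sigma_i$. Inner automorphisms act trivially on the trace, so $f\circ s_i$ is conjugate to $f$. The leading term of the conjugation is a unit of $\CC[W]$ which acts on $R$ as $s_i$, hence a multiple of $s_i$. Therefore the class of $f_s$ is $W$-invariant, and it comes from a cocycle $\zeta$ on $\sE$. We remove $f_s$ by composing with the $A_\infty$-automorphism $\exp(-\zeta)$ and applying a homotopy. This does not change the lower terms, so the process converges.

The map $f$ is $\Omega_S$-linear. So the two classes in the second statement have the same restriction to $HH^*(\Omega_R,\sE)$, and they are equal.
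\end{proof}

We fix such a choice. The $\sE$-module $\HH^0(R)$ is $R$ tensored with a character of $W$. Replacing all $s_i\in\sE$ by $-s_i$ if necessary, we assume that this character is trivial.

\subsection{The Hilbert scheme}\label{sec:hilb}
Let $A=\CC[x_1,\dots,x_n,y_1,\dots,y_n]$, with $y_i$ of weight $t$, and let $\sA=A\rtimes W$. Let $J\subset A$ be the ideal generated by the alternating polynomials. We use the following results \cite{BKR,Br,H1,H2,H3}.
\begin{itemize}
\item The Procesi bundle $\cP$ has $\End(\cP)=\sA$ and no higher self-extensions. The functor $R\Gamma(\cP\otimes-)$ is an equivalence with the derived category of $\sA$-modules.
\item For $k\ge0$ this functor sends $\cO(k)$ to $J^k\otimes\sgn^k$. The ideal $J^k$ is free over $\CC[y]$ and equals $\bigcap_{i<j}(x_i-x_j,y_i-y_j)^k$.
\item The bundle $\cO(1)$ is ample. It has a section $\Delta_\lambda$ of weight $T_\lambda$ that does not vanish at $I_\lambda$.
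\item The variety $Z$ is irreducible of dimension $n-1$. For large $k$,
\begin{equation}\label{eq:catalan}
\dim H^0(Z,\cO(k))=\frac1{kn+1}\binom{kn+n}{n}.
\end{equation}
\item We have $U=\mathrm{Spec}\,S[z_0,\dots,z_{n-1}]$, where $h=\sum z_jx^j$ and $z_j$ has weight $tq^{-j}$. Also $\cP|_U=\pi^*R$ and $Z\cap U=\mathrm{Spec}\,\CC[z_1,\dots,z_{n-1}]$.
\end{itemize}

The equivalence passes to periodic complexes, as in \cite{HL}. It identifies $\cD$ with the category of perfect dg $\sA$-modules, and $\cP^\vee$ with $\sA$. On either side there is a finite spectral sequence
\begin{equation}\label{eq:ss}
\Ext^s(\cH^*\cE,\cH^*\cE')\Longrightarrow\Hom^*(\cE,\cE'),
\end{equation}
whose differentials raise $s$ by at least two. Here $\cH^*$ is the cohomology sheaf, or the cohomology module. We note two consequences. First, $\bH(\cE(k))=H^0((\cH^*\cE)(k))$ for large $k$. Second, an object is isomorphic to its cohomology if the latter has no self-extensions of degree $\ge2$.

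The support of an object of $\cD$ is closed and $T$-stable. If it is not empty, it contains some $I_\lambda$. If it meets $U$, it contains $I_{(n)}$. The support of a tensor product is the intersection of the supports.

\subsection{Functionals on the trace}\label{sec:functionals}
A \emph{functional} is an exact functor $\Phi$ from $\cT_n$ to complexes such that $H^*\Phi(\tr R)$ is finitely generated over $S$. The same finiteness then holds on all objects. We write $\Phi(X)$ for $\Phi(\tr X)$.

By Theorem~\ref{thm:trace}, a functional is the same as a dg $\sE$-module $M=\Phi(R)$ with finitely generated cohomology. Its Koszul dual is the dg $\sA$-module
\[
\kappa(M)=\Big(M[y_1,\dots,y_n],\ D=d+\sum_iy_i\theta_i\Big),\qquad \kappa(M)\otimes_{\CC[y]}\CC=M.
\]
The module $R\rtimes W$ generates the category of functionals. Its derived endomorphism algebra is $\sA$, and $\kappa(R\rtimes W)=\sA$. So $\kappa$ is an equivalence between functionals and perfect $\sA$-modules. Let $\bF_\Phi\in\cD$ be the complex that corresponds to $\Phi$. For example, $\HH^0$ corresponds to $\cO$.

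For $Y\in\cT_n$, evaluation at $Y$ is corepresented by the functional $\Hom(Y,-)$. Let $\cS_Y\in\cD$ be the dual of the complex of this functional. Then $\cS\colon\cT_n\to\cD$ is fully faithful, and
\begin{equation}\label{eq:pairing}
\Phi(Y)\simeq R\Gamma(\bF_\Phi\otimes\cS_Y)
\end{equation}
naturally in both variables. For example, $\cS_R=\cP\otimes_{\CC[y]}\CC$. We set
\[
\bS_\gamma=t^{-(n-1)/2}\,\cS_{F_\gamma}.
\]

\section{The full twist}\label{sec:twist}

Precomposing functionals with the insertion of the full twist defines an autoequivalence $\sTw$ of $\cD$. In view of \eqref{eq:pairing}, Proposition~\ref{prop:twist} says that $\sTw\cong-\otimes\cO(1)$. We first prove this on line bundles, and then show that no other autoequivalence has the same symmetries.

\subsection{Vector fields}
An autoequivalence of $\cD$ acts on $HH^*(\sA)=\bigoplus_sHH^s(\sA)$. It preserves the product and the bracket, though not necessarily $s$. By \cite{GK},
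\begin{equation}\label{eq:HHA}
HH^s(\sA)=\Big(\bigoplus_{w\in W}\Gamma\big(V^w,\Lambda^{s-\mathrm{codim}V^w}T_{V^w}\big)\otimes\det N_w\Big)^W,
\end{equation}
where $V=\mathrm{Spec}\,A$ and $N_w$ is the normal space of the fixed locus $V^w$. Thus $HH^0=A^W$ is the quotient of $HH^*$ by its nilradical, and $HH^1$ consists of the invariant vector fields. Put $v_r=\sum_ix_i^{r-1}\partial_{y_i}$ for $r\ge1$.

\begin{lemma}\label{lem:fields}
Both $\sTw$ and $-\otimes\cO(1)$ fix the classes $v_r$ and act trivially on the quotient $A^W$.
\end{lemma}

\begin{proof}
Tensoring with $\cO(1)$ preserves each $HH^s$ and fixes $HH^0$. An invariant vector field is determined by its action on $A^W$, so $HH^1$ is fixed too.

The insertion of the full twist is $\Omega_S$-linear, so $\sTw$ fixes the classes of $p_r$ and $dp_r$. By Lemma~\ref{lem:strict}, the class of $dp_r/r$ is multiplication by $\sum x_i^{r-1}\theta_i$. On $\kappa(M)$ this operator is $[v_r,D]$, which is the action of the Hochschild class of the derivation $v_r$. So $v_r$ is fixed.

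The automorphism $\phi$ of $A^W$ induced by $\sTw$ therefore preserves the weights, fixes $S$ and commutes with all $v_r$. The fraction field of $A^W$ is $\mathrm{Frac}(S)(z_0,\dots,z_{n-1})$, and $v_{j+1}=\partial/\partial z_j$ for $j<n$. Hence $\phi(z_j)-z_j\in\mathrm{Frac}(S)$. This element has weight $tq^{-j}$, so it is zero.
\end{proof}

\subsection{Line bundles}

\begin{prop}\label{prop:lines}
For $k\ge0$ we have $\sTw^k(\cO)\cong\cO(k)$.
\end{prop}

\begin{proof}
Let $\mathbf M_k=\kappa(\HH^0(F_{Tw}^k))$ be the dg module of $\sTw^k(\cO)$, and let $M_k$ be its cohomology. By Lemma~\ref{lem:fields} the natural map $A^W\to\End^*(\mathbf M_k)$ is an isomorphism.

\emph{Step 1: the character.} By \cite{GH}, the cohomology of $\HH^0(F^k_{Tw})$ is $J^k/(y)J^k$. There is no shift, because both have degree zero part $q^{k\binom n2}R$. This space is even, so the $y$-adic spectral sequence of $\mathbf M_k$ degenerates. Thus $M_k$ is even and free over $\CC[y]$, and $\ch M_k=\ch J^k$.

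\emph{Step 2: $M_k$ is an ideal.} Complete at a point of $V/W$ over which $W$ acts freely. There $\sA$ is Morita equivalent to its center, and $\mathbf M_k$ has a minimal model which is free of some rank $\rho$. Its endomorphism complex is minimal of rank $\rho^2$ and is quasi-isomorphic to the center. So $\rho=1$, and $M_k$ is invertible off the diagonals.

Since $M_k$ is free over $\CC[y]$, it has no sections supported on the diagonals. Hence it is torsion free of rank one. We can write $M_k=\mu\,I\otimes\chi_k$, where $\mu$ is a monomial, $\chi_k$ is a character of $W$, and $I$ is a graded $W$-stable ideal whose zero set lies in the union of the diagonals. Let $\ell$ be the length of $A/I$ at the generic point of a diagonal. Expanding at $q=t=1$, we get
\[
\ch M_k/\ch A=\mu\Big(1-\tbinom n2\,\ell\,(1-q)(1-t)+\text{higher order terms}\Big).
\]
Comparison with $J^k$ gives $\mu=1$ and $\ell=\binom{k+1}2$.

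\emph{Step 3: $I=J^k$.} \'Etale locally at the generic point of a diagonal, $\sA$ is Morita equivalent to $O\rtimes\ZZ/2$. Here $O=\Bbbk[x,y]_\fm$, where $\Bbbk$ is the function field of the diagonal and $\fm=(x,y)$. The group acts by $-1$ on $x=x_1-x_2$ and $y=y_1-y_2$. Ideals of $O$ have projective dimension at most one, so \eqref{eq:ss} degenerates there. Thus
\begin{equation}\label{eq:odd}
\Ext^1_O(M_k,M_l)^{\ZZ/2}\ \text{ is the odd part of the localization of }\ \Hom^*(\mathbf M_k,\mathbf M_l).
\end{equation}
For $l=k$ this space vanishes. It contains $\Hom_O(I,O/I)^{\ZZ/2}$. The invariant derivations $x\partial_x$, $x\partial_y$, $y\partial_x$, $y\partial_y$ define elements of the latter space, so they preserve $IO$. Therefore $IO$ is a power of $\fm$, and the value of $\ell$ gives $IO=\fm^k$. It follows that $I\subset\bigcap(x_i-x_j,y_i-y_j)^k=J^k$. The characters agree, so $I=J^k$.

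The module $J^k$ has no higher self-extensions, since $\cO(k)$ has none. Hence $\mathbf M_k\cong J^k\otimes\chi_k$.

\emph{Step 4: the signs.} For all $k$ we have
\begin{equation}\label{eq:signs}
\Hom^*(\mathbf M_k,\mathbf M_{k+1})\cong\Hom^*(\mathbf M_0,\mathbf M_1)=(J\otimes\chi_1)^W,
\end{equation}
and this space is even. For $k\ge1$, a nonscalar endomorphism of $\fm^k/\fm^{k+1}$ gives a nonzero invariant class in $\Ext^1_O(\fm^k,\fm^{k+1})$. So \eqref{eq:odd} forces $\chi_{k+1}=\chi_k\cdot\sgn$ for $k\ge1$.

For $k=1$ the left side of \eqref{eq:signs} is then $\Hom^*(\cO(1),\cO(2))$, the space of alternating polynomials. It has an element of weight $q^{\binom n2}$. The only elements of $J$ of this weight are the multiples of the Vandermonde determinant. Thus $\chi_1=\sgn$ and $\chi_k=\sgn^k$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:twist}}
Let $\Psi=\sTw\circ(-\otimes\cO(-1))$. It fixes the classes $v_r$, and $\Psi\cO(k)\cong\cO(k)$ for $k\ge1$. We must show that $\Psi\cong\mathrm{id}$.

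We begin as in \cite{BO}. For $l\ge k\ge1$ the functor $\Psi$ acts on $\Hom^*(\cO(k),\cO(l))$ by a graded $A^W$-linear automorphism. This module is torsion free of rank one and $A^W$ is normal, so the automorphism is a scalar. We rescale the isomorphisms $\Psi\cO(k)\cong\cO(k)$ to make the scalars equal to $1$ for $l=k+1$. By multiplicativity they are then all equal to $1$.

The sheaf $\cH^*(\cE^\vee)$ is associated with the graded module $\bigoplus_k\Hom^*(\cE,\cO(k))$. So we get an isomorphism $\cH^*(\cE^\vee)\cong\cH^*((\Psi\cE)^\vee)$, natural in $\cE$. For $\cE=\cP^\vee$ it lifts to an isomorphism $\Psi\cP^\vee\cong\cP^\vee$, because $\cP$ has no higher self-extensions. By naturality $\Psi$ is the identity on $\End^*(\cP^\vee)$. Thus $\Psi$ is given by an $A_\infty$-automorphism $(\mathrm{id},\psi_2,\psi_3,\dots)$ of $\sA$.

The first nonzero higher term $\psi_s$ defines a class $\xi\in HH^s(\sA)$ of weight $\tau^{1-s}$. If $\xi=0$, a homotopy removes $\psi_s$. So it is enough to prove that $\xi$ is always zero. The component of $\Psi(v_r)-v_r$ in $HH^s$ is $\pm[\xi,v_r]$. Hence the Lie derivative of $\xi$ along every $v_r$ vanishes.

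Consider the component $\xi_w$ in \eqref{eq:HHA}. If $w$ has $l$ cycles, then $V^w=(\CC^2)^l$, with coordinates $x_i,y_i$. The line $\det N_w$ has weight $(qt)^{l-n}$. The fields $v_r$ are Hamiltonian, so they act on it trivially. Take a monomial of $\xi_w$ of degree $\alpha$ in $x$ and $\alpha'$ in $y$, with $\delta$ factors $\partial_{x_i}$ and $\delta'$ factors $\partial_{y_i}$. Since $s=\delta+\delta'+2(n-l)$, the condition on the weight reads
\begin{equation}\label{eq:weights}
2\alpha=1+\delta-\delta',\qquad 2\alpha'=1+\delta'-\delta .
\end{equation}
Let $N_i$ be the operator which replaces $\partial_{x_i}$ by $\partial_{y_i}$. Invariance under the $v_r$ says that for every polynomial $h$
\[
\sum_ih(x_i)\,\frac{\partial\xi_w}{\partial y_i}=\sum_ih'(x_i)\,N_i\xi_w .
\]
At a point with distinct $x_i$, the numbers $h(x_i)$ and $h'(x_i)$ are arbitrary. So $\partial\xi_w/\partial y_i=0$ and $N_i\xi_w=0$ for all $i$. The first equation gives $\alpha'=0$, and then $\delta=\delta'+1$ by \eqref{eq:weights}. The second says that $\partial_{x_i}$ occurs only together with $\partial_{y_i}$, so $\delta\le\delta'$. No monomial satisfies both conditions, and $\xi=0$.\qed

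\section{Homology of cables}\label{sec:cables}

\subsection{The complex of the companion}
Write $K=L(\beta)$ with $\beta\in\Br_m$. After stabilizations we may assume that $e(\beta)=0$. Let $\beta^{(n)}\in\Br_{mn}$ be obtained by replacing each strand with $n$ parallel strands. Then $K(\gamma)$ is the closure of $\beta^{(n)}\gamma$, where $\gamma$ acts on the first $n$ strands.

Lemma~\ref{lem:conj} applies to $b=\beta^{(n)}$ and $\cA=\cC_n^{\otimes m}\subset\cC_{mn}$. Since $K$ is a knot, $w$ permutes the $m$ factors cyclically. So $\Tr(\cA,\cA_w)$ is the cyclic tensor product over $\cC_n$ of $m$ copies of the regular bimodule. Performing $m-1$ of these tensor products identifies it with $\cT_n$, and sends $X\boxtimes R\boxtimes\dots\boxtimes R$ to $\tr X$. Thus \eqref{eq:insert} becomes a functor
\[
\Cab\colon\cT_n\to\cT_{mn},\qquad \tr X\mapsto\tr\big(F_{\beta^{(n)}}\otimes(X\boxtimes R\boxtimes\dots\boxtimes R)\big).
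\]

Put $\Phi_K^j=\HH^j\circ\Cab$. The cohomology of $\Phi^j_K(R)$ is finitely generated over the ring in $mn$ variables. Every component of the closure of $\beta^{(n)}$ passes through the first $n$ strands, so this cohomology is finitely generated over $R$. Hence $\Phi^j_K$ is a functional. We define
\[
\Phi_K=(ut)^{-(m-1)n/2}\bigoplus_ja^j\,\Phi_K^j,\qquad \bF_K=\bF_{\Phi_K}.
\]

\begin{proof}[Proof of \eqref{eq:main}]
The braid $\beta^{(n)}\gamma$ has $mn$ strands and exponent sum $e(\gamma)$. By \eqref{eq:HHH} and \eqref{eq:pairing},
\[
\HHH(K(\gamma))=u^{g(\gamma)}t^{-(n-1)/2}H^*\Phi_K(F_\gamma)=u^{g(\gamma)}\,\bH(\bF_K\otimes\bS_\gamma).
\]
Now replace $\gamma$ by $\gamma\cdot Tw^k$. This adds $k\binom n2$ to $g(\gamma)$, and $\bS_{\gamma\cdot Tw^k}\cong\bS_\gamma(k)$ by Proposition~\ref{prop:twist}.
\end{proof}

\subsection{The colored complex}\label{sec:colored}
Let $E$ be the summand of $\tr R$ cut out by the antisymmetrizer of $W$. It represents the circle colored by $\Lambda^n$ \cite{GW,GHW}. The colored complex of $K$ is
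\[
C_n(K)=q^{-\binom n2}\,\Phi_K(E).
\]
The algebra $\End(E)$ has cohomology $\Omega_R^W$, so the structure map $\Omega_S\to\End(E)$ is a quasi-isomorphism. We call a dg $\Omega_S$-module \emph{trivial} if it is quasi-isomorphic to the restriction of a complex of $S$-modules along the truncation $\Omega_S\to S$.

\begin{lemma}\label{lem:trivial}
The $\Omega_S$-module $\Phi_K(E)$ is trivial.
\end{lemma}

\begin{proof}
Let $S'$ be generated by the first $n$ power sums $p'_r$ of all $mn$ variables. The functor $\Cab$ is $\Omega_{S'}$-linear. The algebra $\Omega_{S'}$ acts on its source through a map $\phi$ to the $w$-twisted Hochschild chains of $S^{\otimes m}$. Our identification of the source with $\cT_n$ turns these chains into $\Omega_S$.

The twisted chains are computed by the Koszul complex $S^{\otimes m}[\eta_r^{(i)}]$, where $i\in\ZZ/m$ and the differential sends $\eta_r^{(i)}$ to $p_r^{(i)}-p_r^{(i+1)}$. Its cohomology is freely generated by $p_r^{(1)}$ and $\sum_i\eta_r^{(i)}$, for $r\le n$. In cohomology
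\[
\phi(p'_r)=m\,p_r^{(1)},\qquad\phi(dp'_r)=\sum_i\eta_r^{(i)}.
\]
So $\phi\colon\Omega_{S'}\to\Omega_S$ is a quasi-isomorphism.

It remains to show that $\HH^j(Y)$ is a trivial $\Omega_{S'}$-module for every $Y\in\cT_{mn}$. Let $R'$ and $\bE'$ be the algebras $R$ and $\bE$ for $mn$ strands. Then $\HH^j(Y)=\Hom(\tr R',Y)\otimes_{\bE'}\HH^j(R')$. The module $\HH^j(R')$ lies in degree zero and $\bE'$ lies in degrees $\le0$. So this module is restricted from $H^0(\bE')$, on which $\Omega_{S'}$ acts through $S'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chart}]
Let $\Sigma\subset U$ be the zero section $z=0$ of $\pi$. It is closed in $\Hilb_n$. We first check that $\cS_E\cong\cO_\Sigma(1)$. By \eqref{eq:pairing}, $R\Hom(\cP,\cS_E)$ is the antisymmetric part of $\sA/(y)$, which is the module $R\otimes\sgn$. Also
\[
R\Hom(\cP,\cO_\Sigma(1))=q^{\binom n2}\Hom_S(R,S)\cong R\otimes\sgn ,
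\]
so the two complexes are isomorphic. Since $\cS$ is fully faithful, $\End(\cO_\Sigma)\simeq\Omega_S$. Hence $\bF_K|_\Sigma\simeq C_n(K)$ as a module over this algebra.

Koszul duality in the variables $z_j$ shows that restriction to $\Sigma$ is a fully faithful functor from perfect dg $S[z]$-modules to dg modules over $\End(\cO_\Sigma)$. It sends $\pi^*C$ to $C$ with the trivial module structure. By Lemma~\ref{lem:trivial}, the complexes $\bF_K|_U$ and $\pi^*C_n(K)$ have isomorphic images.
\end{proof}

\subsection{The complexes of the patterns}
From now on the closure of $\gamma$ is a knot. Let $\overline F_\gamma$ be the cone of $p_1\colon qF_\gamma\to F_\gamma$, and put $\overline\bS_\gamma=t^{-(n-1)/2}\cS_{\overline F_\gamma}$. The homology of a knot is free over $\CC[x]$, and $p_1$ acts on it as $nx$. So the proof of \eqref{eq:main} gives
\begin{equation}\label{eq:reduced}
(1+a)\,P\big(K(\gamma\cdot Tw^k)\big)=u^{g(\gamma)+k\binom n2}\ch\bH\big(\bF_K\otimes\overline\bS_\gamma(k)\big).
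\end{equation}
For the same reason $\bH(\overline\bS_\gamma(k))$ is finite dimensional for all $k$. Hence the support of $\overline\bS_\gamma$ is proper. It is $T$-stable, so it lies in $Z$.

The next proposition and \eqref{eq:reduced} imply \eqref{eq:punctual}, which completes the proof of Theorem~\ref{thm:main}. Its first step is a version of the computation for Coxeter braids in \cite{GW}.

\begin{prop}\label{prop:cox}
We have $\overline\bS_c\cong\cO_Z$.
\end{prop}

\begin{proof}
Let $\Phi_0$ be the functional with $\Phi_0(R)=R\rtimes W$. It corresponds to $\cP^\vee$, and its $W$-invariant part is $\HH^0$. For a Soergel bimodule $X$, the value $\Phi_0(X)=H^0\Hom(\tr R,\tr X)$ is a free $R$-module. So
\[
N=R\Hom(\cP,\overline\bS_c)=t^{-(n-1)/2}\Phi_0(\overline F_c)
\]
is a complex of free $R$-modules of length $n$. Its cohomology is finite dimensional, because $\overline\bS_c$ is supported on $Z$. By the acyclicity lemma, the only cohomology is the cokernel of the last differential
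\[
q\,\Phi_0(R)\oplus\bigoplus_i\Phi_0(B_i)\longrightarrow\Phi_0(R).
\]
The target is spanned by classes of endomorphisms of products $Y$ of the $B_i$. If $Y$ begins with $B_i$, then $B_i\otimes Y\to Y$ is split surjective, and these classes lie in the image. For $Y=R$, the multiples of $x_i-x_{i+1}$ and of $p_1$ lie in the image. So the cokernel is spanned by the class of $\mathrm{id}_R$. Its $W$-invariant part is nonzero, since $L(c)$ is the unknot. Thus $H^*(N)=\CC$, of weight $1$.

Next we show that $N\simeq\CC$ as a dg module. Grade by the sum of the exponents of $q$ and $t$, so that $x_i$, $y_i$ and the differential have degree one. Take the sum of $N^{>0}$ and a graded $W$-stable complement to the cycles in $N^0$. This is an acyclic dg submodule. The quotient lies in degrees $\le0$, so a representative of the cohomology class spans a quasi-isomorphic submodule $\CC$. (Summands of non-integral degree are acyclic and may be discarded first.)

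Hence $\overline\bS_c$ is the periodization of the bounded complex of sheaves $\cK=(\cP\otimes_A\CC)^W$. The sheaf $\cH^0(\cK)=\cO/((x,y)\cP)^W$ surjects onto $\cO_Z$. For large $k$,
\[
\sum_i\dim H^0\big(\cH^i(\cK)(k)\big)=\dim\bH(\overline\bS_c(k)).
\]
The right side is the rank of the reduced homology of the torus knot $T(n,kn+1)$ in the lowest $a$-degree. By \cite{Ho1,Me} it is the number \eqref{eq:catalan}. Therefore $\cH^0(\cK)=\cO_Z$, and the other cohomology sheaves vanish.
\end{proof}

\begin{prop}\label{prop:pattern}
We have $\overline\bS_\gamma|_U\cong q^{g(\gamma)}\cO_{Z\cap U}$.
\end{prop}

\begin{proof}
We claim that $\cS_X|_U=0$ whenever $X\in\cC_n$ is acyclic as a complex of bimodules. Let $\Phi'(X)$ be the derived tensor product $X\otimes_{R\otimes R}R$. This is a trace on the derived category of bimodules, so it defines a functional. Let $\bF'\neq0$ be its complex.

The space $\bH(\bF'\otimes\cS_R(k))=q^{k\binom n2}\Omega_R$ lies in degrees $\le0$ for all $k$. Suppose that $I_\lambda$ is in the support of $\bF'$. It is also in the support of $\cS_R$. So for some large $k$ this space has an element which is not killed by any power of $\Delta_\lambda$. For $\lambda\ne(n)$ the section $\Delta_\lambda$ has positive degree, so $\lambda=(n)$. The support of $\bF'$ contains a fixed point, and therefore it contains $I_{(n)}$.

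If $X$ is acyclic, then $\Phi'(F^k_{Tw}\otimes X)=0$ for all $k$, so $\bF'\otimes\cS_X=0$. Hence the support of $\cS_X$ does not contain $I_{(n)}$, and it misses $U$. This proves the claim.

The inclusion of $H^0$ is a quasi-isomorphism of complexes of bimodules $qR\to F_{\sigma_i}^2$. It gives a map $qF_{\sigma_i}^{-1}\to F_{\sigma_i}$ with acyclic cone. So changing a negative crossing of $\gamma$ to a positive one multiplies $\overline\bS_\gamma|_U$ by $q$, and it adds $1$ to $g(\gamma)$. The braid $\gamma$ is obtained from $c$ by conjugation and crossing changes, and $g(c)=0$. The statement now follows from Proposition~\ref{prop:cox}.
\end{proof}

\subsection{Poincar\'e polynomials}
Let $\cG=\cH^*(\bF_K\otimes\overline\bS_\gamma)$. It is an equivariant coherent sheaf supported on $Z$. Theorem~\ref{thm:chart} and Proposition~\ref{prop:pattern} give
\begin{equation}\label{eq:GU}
\cG(U)\cong q^{g(\gamma)}\,H^*\big(C_n(K)\otimes_S\CC\big)\otimes\CC[z_1,\dots,z_{n-1}].
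\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:RJ}]
For large $k$ the hypercohomology in \eqref{eq:reduced} is $H^0(\cG(k))$, and its character is the equivariant Euler characteristic of $\cG(k)$. By the localization formula this equals $\sum_\lambda T_\lambda^kr_\lambda$, where $r_\lambda$ is the contribution of $\cG$ at $I_\lambda$. Put $R_\lambda=u^{g(\gamma)}r_\lambda/(1+a)$. The contribution at $I_{(n)}$ is $\ch\cG(U)$, so \eqref{eq:GU} gives the formula for $R_{(n)}$.

The weights $q^{\binom n2}$ and $t^{\binom n2}$ each occur once among the $T_\lambda$. Their coefficients are therefore determined by the sequence of Poincar\'e polynomials. These polynomials are symmetric in $q$ and $t$, which gives $R_{(1^n)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
Write $p=r+kn$ with $0<r<n$ and take $\gamma=c^r$. By \eqref{eq:GU}, the length of $\cG$ at the generic point of $Z$ is $2^nd_n(K)$. The leading term of a Hilbert polynomial is proportional to this length. So \eqref{eq:reduced} and \eqref{eq:catalan} give, for large $k$,
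\[
2\dim\overline{\HHH}(K_{n,p})=\dim H^0(\cG(k))=2^nd_n(K)\,\frac{(kn)^{n-1}}{n!}+O(k^{n-2}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
The last formula is Theorem~\ref{thm:RJ} for $\gamma=\sigma_1$. For the first two we use \eqref{eq:punctual} with $Z=\mathbb P^1$. Sheaves on $\mathbb P^1$ have no extensions of degree $\ge2$, so $\bF_K|_Z$ is isomorphic to its cohomology $\cG$. Write $\cG$ as the sum of a vector bundle $\mathcal V$ and a torsion sheaf. By \eqref{eq:GU}, the torsion is supported at $I_{(1,1)}$. Let $\nu$ be its character, and write $\chi(\mathcal V(k))=q^kX+t^kY$. Then $\ch\bH(\cG(k))$ equals
\[
q^kX+t^k(Y+\nu)\quad\text{for }k\gg0,\qquad\qquad -\tau q^kX+t^k(\nu-\tau Y)\quad\text{for }k\ll0 .
\]
Both expressions are symmetric in $q$ and $t$. Let $X^*$ be $X$ with $q$ and $t$ exchanged. We get $Y+\nu=X^*$ and $\nu-\tau Y=-\tau X^*$. Hence $(1+\tau)\nu=0$, and there is no torsion.

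By the equivariant form of Grothendieck's theorem, $\cG=\bigoplus_i\mu_i\cO(l_i)$. The fiber at $I_{(2)}$ is computed by \eqref{eq:GU}, and this gives the first formula. The second follows from $\ch\bH(\mathbb P^1,\cO(d))=h(d)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{OR1} A.~Oblomkov, L.~Rozansky, Knot homology and sheaves on the Hilbert scheme of points on the plane, \emph{Selecta Math.} 24 (2018).

\bibitem{OR2} A.~Oblomkov, L.~Rozansky, Affine braid group, JM elements and knot homology, \emph{Transform. Groups} 24 (2019).

\bibitem{RJ} M.~Rosso, V.~Jones, On the invariants of torus knots derived from quantum groups, \emph{J. Knot Theory Ramifications} 2 (1993).

\bibitem{KR} M.~Khovanov, L.~Rozansky, Matrix factorizations and link homology II, \emph{Geom. Topol.} 12 (2008).

\bibitem{Kh} M.~Khovanov, Triply-graded link homology and Hochschild homology of Soergel bimodules, \emph{Internat. J. Math.} 18 (2007).

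\bibitem{GNR} E.~Gorsky, A.~Negu\c t, J.~Rasmussen, Flag Hilbert schemes, colored projectors and Khovanov--Rozansky homology, \emph{Adv. Math.} 378 (2021).

\bibitem{HL} Q.~P.~Ho, P.~Li, Graded character sheaves, HOMFLY-PT homology, and Hilbert schemes of points on $\CC^2$, arXiv:2305.01306.

\bibitem{GW} E.~Gorsky, P.~Wedrich, Evaluations of annular Khovanov--Rozansky homology, arXiv:1904.04481.

\bibitem{GHW} E.~Gorsky, M.~Hogancamp, P.~Wedrich, Derived traces of Soergel categories, arXiv:2002.06110.

\bibitem{CGHM} C.~Caprau, N.~Gonz\'alez, M.~Hogancamp, M.~Mazin, Khovanov--Rozansky homology of Coxeter knots and Schr\"oder polynomials for paths under any line, arXiv:2407.18123.

\bibitem{We} P.~Wedrich, Exponential growth of colored HOMFLY-PT homology, arXiv:1602.02769.

\bibitem{Pi} J.~Piontkowski, Topology of the compactified Jacobians of singular curves, \emph{Math. Z.} 255 (2007).

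\bibitem{DMMSS} P.~Dunin-Barkowski, A.~Mironov, A.~Morozov, A.~Sleptsov, A.~Smirnov, Superpolynomials for torus knots from evolution induced by cut-and-join operators, \emph{J. High Energy Phys.} (2013).

\bibitem{CD} I.~Cherednik, I.~Danilenko, DAHA and iterated torus knots, \emph{Algebr. Geom. Topol.} 16 (2016).

\bibitem{Ca} S.~Cautis, Remarks on coloured triply graded link invariants, \emph{Algebr. Geom. Topol.} 17 (2017).

\bibitem{Ho2} M.~Hogancamp, Categorified Young symmetrizers and stable homology of torus links, \emph{Geom. Topol.} 22 (2018).

\bibitem{GHM} E.~Gorsky, M.~Hogancamp, A.~Mellit, Tautological classes and symmetry in Khovanov--Rozansky homology, \emph{Duke Math. J.} 173 (2024).

\bibitem{Ra} J.~Rasmussen, Some differentials on Khovanov--Rozansky homology, \emph{Geom. Topol.} 19 (2015).

\bibitem{So} L.~Solomon, Invariants of finite reflection groups, \emph{Nagoya Math. J.} 22 (1963).

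\bibitem{LMRSW} Y.~L.~Liu, A.~Mazel-Gee, D.~Reutter, C.~Stroppel, P.~Wedrich, A braided monoidal $(\infty,2)$-category of Soergel bimodules, arXiv:2401.02956.

\bibitem{BKR} T.~Bridgeland, A.~King, M.~Reid, The McKay correspondence as an equivalence of derived categories, \emph{J. Amer. Math. Soc.} 14 (2001).

\bibitem{Br} J.~Brian\c con, Description de $\mathrm{Hilb}^n\CC\{x,y\}$, \emph{Invent. Math.} 41 (1977).

\bibitem{H1} M.~Haiman, $t,q$-Catalan numbers and the Hilbert scheme, \emph{Discrete Math.} 193 (1998).

\bibitem{H2} M.~Haiman, Hilbert schemes, polygraphs and the Macdonald positivity conjecture, \emph{J. Amer. Math. Soc.} 14 (2001).

\bibitem{H3} M.~Haiman, Vanishing theorems and character formulas for the Hilbert scheme of points in the plane, \emph{Invent. Math.} 149 (2002).

\bibitem{GK} V.~Ginzburg, D.~Kaledin, Poisson deformations of symplectic quotient singularities, \emph{Adv. Math.} 186 (2004).

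\bibitem{GH} E.~Gorsky, M.~Hogancamp, Hilbert schemes and $y$-ification of Khovanov--Rozansky homology, \emph{Geom. Topol.} 26 (2022).

\bibitem{BO} A.~Bondal, D.~Orlov, Reconstruction of a variety from the derived category and groups of autoequivalences, \emph{Compositio Math.} 125 (2001).

\bibitem{Ho1} M.~Hogancamp, Khovanov--Rozansky homology and higher Catalan sequences, arXiv:1704.01562.

\bibitem{Me} A.~Mellit, Homology of torus knots, \emph{Geom. Topol.} 26 (2022).

\end{thebibliography}
\end{document}
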